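# The Richter–Thomassen conjecture on crossing-critical graphs is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Richter and Thomassen conjectured in 1993 that every $k$-crossing-critical graph has crossing number at most $k+O(\sqrt k)$. We show that the excess over $k$ can be linear in $k$, even for simple 4-regular 4-connected graphs. This matches the order of the known upper bounds. Degree four is best possible: for graphs of maximum degree three, the excess is $o(k)$.

## 1. Introduction

A graph $G$ is *$k$-crossing-critical* if $\operatorname{cr}(G)\ge k$ and $\operatorname{cr}(G-e)<k$ for every edge $e$. Bokal, Oporowski, Richter and Salazar [3] described almost all such graphs for $k=2$. Dvořák, Hliněný and Mohar [8] described the large ones for each fixed $k$. As noted at the start of [3], a $k$-crossing-critical graph can have crossing number larger than $k$. These structure theorems do not say how much larger.

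Let $M(k)$ be the largest crossing number of a $k$-crossing-critical graph. Richter and Thomassen [11] proved that $M(k)\le \frac52k+16$ and made the following conjecture (see also [2]).

**Conjecture.** There is a constant $c$ such that every nonplanar graph $G$ has an edge $e$ with $\operatorname{cr}(G-e)\ge \operatorname{cr}(G)-c\sqrt{\operatorname{cr}(G)}$. Equivalently, $M(k)\le k+O(\sqrt k)$.

The conjecture holds for graphs with quadratically many edges (see [5]). Barát and Tóth [2] proved $M(k)\le 2k+O(\sqrt k)$. Recently Choi, Gauci, Hliněný, Masařík and Wesolek [6], extending work of Balogh, Leaños and Salazar [1], proved $M(k)\le\frac32k+O(1)$. The best known examples, such as $K_{3,n}$, give only $M(k)-k=\Omega(\sqrt k)$.

We disprove the conjecture, and even the weaker statement $M(k)=(1+o(1))k$.

**Theorem 1.** For every sufficiently large $k$, there are infinitely many simple, 4-regular, 4-connected, $k$-crossing-critical graphs $G$ with
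$$\operatorname{cr}(G)\ge(1+10^{-14})\,k .$$
Consequently, $M(k)-k=\Theta(k)$.

In these graphs, deleting any one edge lowers the crossing number by a fixed proportion. The construction is explicit, and we have not optimized the constant. Our second result shows that, among graphs of bounded degree, such examples must be almost Eulerian.

**Theorem 2.** For all $\Delta$ and $\eta>0$ there is $K_0$ with the following property. Suppose $G$ has maximum degree at most $\Delta$, at least $\eta|V(G)|$ vertices of odd degree, and $\operatorname{cr}(G)\ge K_0$. Then $G$ has an edge $e$ with $\operatorname{cr}(G-e)\ge(1-\eta)\operatorname{cr}(G)$.

Apart from isolated vertices, a crossing-critical graph of maximum degree three is a subdivision of a cubic one. So $k$-crossing-critical graphs of maximum degree three have crossing number $(1+o(1))k$.

**Idea of the construction.** Like the families in [3, 10], our graphs are rings of $n$ tiles. The edges form a flow of value $W$ around the ring, so every edge lies in a cross-section of exactly $W$ edges. Each tile has two special edges, called *links*, that must pass from the outside of the ring to the inside.

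Suppose each link has to cross $W$ edges. Deleting any edge creates a cross-section of $W-1$ edges. Almost all links can be rerouted through it, which saves $2n-O(1)$ of the $O(n)$ crossings.

The difficulty is that the ends of a link lie on the flow, so a link normally need not cross all of it. We overcome this with a gadget that forces one arc to be drawn backwards along the boundary of the ring. The links are attached to such arcs.

## 2. Conventions

Graphs are loopless and may have parallel edges. Drawings are on the sphere or in a disc, and are in general position. We allow an edge to cross itself.

An edge of positive integer *weight* $j$ stands for $j$ parallel edges. The *cost* of a crossing is the product of the two weights, and the cost of a drawing is the sum of the costs of its crossings. The crossing number of the multigraph equals the least cost of a drawing of the weighted graph, since each parallel class can be redrawn along its least crossed member (see, e.g., [7]).

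A *network of value $W$* is an acyclic weighted digraph with a source $s$ and a sink $t$, such that total weight $W$ leaves $s$ and in-weight equals out-weight at all other vertices except $t$. Pairing incoming with outgoing edges at these vertices, in any way we like, decomposes the multigraph into $W$ directed $s$–$t$ paths. We call them *strands*.

## 3. Forcing a backward arc

A *$\lambda$-tripod* is a weighted subdivision of $K_{1,3}$ with two *thin* legs, whose edges have weight $\lambda$, and one *thick* leg, whose edges have weight at least $3\lambda/2$. Its leaves are its *feet*.

**Lemma 3.** Let two vertex-disjoint $\lambda$-tripods be drawn in a closed disc, meeting the boundary exactly in their feet. Suppose the feet alternate, and the two thick feet are opposite in the cyclic order. Then either the cost is at least $3\lambda^2$, or the drawing is *standard*: each thin leg crosses, once, the thin leg of the other tripod with the neighbouring foot, and there are no other crossings.

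*Proof.* Suppose the cost is less than $3\lambda^2$, so there are at most two crossings. The tripods must cross each other, so one of them, $A$, does not cross itself. It cuts the disc into three sectors, each containing one foot of the other tripod $B$.

Two legs of $B$ must leave the sector containing the centre of $B$. Hence each of them crosses $A$ exactly once, and there are no further crossings. If the centre is in the sector of the thick foot of $B$, the drawing is standard. Otherwise each crossing involves a thick leg, and the cost is at least $3\lambda^2$. ∎

We define a weighted digraph $U$ together with a straight-line drawing in $[-10,10]\times[-15,15]$. On the left side of this rectangle place $u_1,\dots,u_7$ at heights
$$14,\ 12,\ 6,\ 3,\ 1,\ 0,\ -12.$$
Inside the rectangle place
$$z=(-8,14),\quad p=(-8,3),\quad q=(-5,1),\quad g=(-6,0),\quad h=(-4,0),\quad c=(-2,0).$$
For each vertex $v$, add its mirror image $v'$ in the vertical axis, and put $v''=v$. Take the following arcs, with weights in parentheses.

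| Part | Arcs |
|---|---|
| 50-tripod $X$ | $u_6\to g$ (89), $g\to h$ (92), $h\to c$ (97), $c\to u_2'$ (50), $c\to u_7'$ (50) |
| 3-tripod $P$ | $u_4\to p$ (5), $p\to g$ (3), $p\to c$ (3) |
| 3-tripod $Q$ | $u_3\to q$ (3), $u_5\to q$ (3), $q\to h$ (5) |
| unit arcs | $u_1\to z$ (1), $z\to p$ (1), $z\to q'$ (1) |

For each listed arc $x\to y$, add the arc $y'\to x'$ with the same weight. This gives tripods $X',P',Q'$ and unit arcs $z'\to u_1'$, $p'\to z'$, $q\to z'$. Finally, add the *backward arc* $f=(z'\to z)$ of weight 1. We call the undirected path $u_1zz'u_1'$ the *roof*.

In-weight equals out-weight at every inner vertex, and the total weight leaving $u_1,\dots,u_7$ is 201. The digraph is acyclic, because its inner vertices have the topological order
$$q,\ c',\ h',\ g',\ p',\ z',\ z,\ p,\ g,\ h,\ c,\ q'.\tag{1}$$

The straight-line drawing has exactly the following crossings.

- The edge $u_2c'$ crosses $cu_2'$, and $u_7c'$ crosses $cu_7'$. These cost 5000.
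- The edges $zp$ and $qz'$ cross $u_2c'$. With mirror images, these cost 200.
- The edge $u_3q$ crosses $pc$, and $u_5q$ crosses $pg$. With mirror images, these cost 36.
- The edge $zp$ crosses $u_3q$, and $qz'$ crosses $pc$. With mirror images, these cost 12.
- The edge $qz'$ crosses $zq'$. This costs 1.

The total cost is 5249.

**Lemma 4.** Draw $U$ in a closed disc so that it meets the boundary exactly in $u_1,\dots,u_7,u_7',\dots,u_1'$, in this cyclic order. Then the cost is at least 5249. If equality holds, then

(a) no edge of the roof is crossed, and

(b) some arc entering $z'$ crosses some arc leaving $z$.

*Proof.* Suppose the cost is at most 5249.

*The heavy tripods.* Since $3\cdot50^2>5249$, Lemma 3 shows that $X\cup X'$ is standard and costs 5000. Let $\xi$ be the crossing of $u_2c'$ and $cu_2'$. Consider three faces of $X\cup X'$ in the disc:

- $F_0$, cut off by the curve $u_2\xi u_2'$, with $u_1,u_1'$ on its boundary;
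- $F$, cut off by $u_2\,\xi\,c\,h\,g\,u_6$, with $u_3,u_4,u_5$ on its boundary;
- $F'$, cut off by $u_2'\,\xi\,c'\,h'\,g'\,u_6'$.

The faces $F$ and $F'$ share no edge segment. The faces $F_0$ and $F$ share only the segment $u_2\xi$.

*Crossings with the heavy tripods.* At most 249 remains. So the other edges that cross $X\cup X'$, counted once per crossing, have total weight at most 4. The edge $u_4p$ therefore forces $p\in F$, and the edges $u_3q,u_5q$ force $q\in F$. Likewise $p',q'\in F'$.

Each of the paths $pzq'$ and $qz'p'$ now crosses $X\cup X'$ at least twice. So each does so exactly twice, and no other edge crosses $X\cup X'$. It follows that $z,z'\in F_0$, that $P\cup Q$ lies in the closure of $F$, and that $zp$ and $z'q$ enter $F$ through $u_2\xi$ and stay there. The mirror statements hold in $F'$. We have accounted for cost 5200.

*The light tripods.* The feet of $P$ and $Q$ occur around $F$ in the order $u_3,u_4,u_5,g,h,c$, so Lemma 3 applies. If $P\cup Q$ is not standard, it costs at least 27.

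If it is standard, it costs 18. In that case $p$ lies in the part of $F$ cut off by $u_3qu_5$, and $q$ lies in the part cut off by $gpc$. Hence $zp$ crosses $Q$ and $z'q$ crosses $P$, bringing the cost inside $F$ to at least 24.

The same holds in $F'$. Since $24+27>49$, both pairs are standard. We have now accounted for cost 5248, so each of $zp$ and $z'q$ crosses $P\cup Q$ exactly once.

*The last crossing.* Let $\zeta$ be the crossing of $u_3q$ and $pc$, and define $\zeta'$ symmetrically. The edges $zp$ and $z'q$ both enter the face of $P\cup Q$ in $F$ cut off by $u_3\zeta c$. So $zp$ crosses the segment $u_3\zeta$, and $z'q$ crosses $\zeta c$.

The curve $u_3\,\zeta\,c\,\xi\,c'\,\zeta'\,u_3'$ cuts off a disc containing $z$ and $z'$. By the above and its mirror image, the edges
$$zp,\quad z'q,\quad zq',\quad z'p'$$
leave this disc in the order listed. Therefore $pzq'$ crosses $qz'p'$, which is (b). The cost is now exactly 5249, and none of the crossings involves the roof. ∎

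Add to $U$ three vertices $s,m,t$ and the directed path
$$s\,u_1\cdots u_7\,m\,u_7'\cdots u_1'\,t,$$
called the *spine*. Give its first arc weight 11000, and determine its other weights by flow conservation. They are all at least $11000-201=10799$.

Take two copies of the resulting network and identify their vertices $s$, their vertices $m$, and their vertices $t$. Call the result $H$. Bars denote objects in the second copy. Put
$$w=22000,\qquad \sigma=2\cdot5249=10498.$$
Then $H$ is a network of value $w$.

It has a *standard drawing* of cost $\sigma$. Draw the two spines from left to right, touching at $m$. Place the above drawing of $U$ over the upper spine, and its reflection under the lower spine. The outer face is bounded by the cycle $O$ formed by the two roofs and the four spine edges at $s$ and $t$.

**Lemma 5.** Suppose $H$ is drawn on the sphere with cost at most $\sigma$, and some face $\Omega$ contains the interior of a simple $s$–$t$ curve $\gamma$. Then the cost is exactly $\sigma$, both copies of $U$ satisfy (a) and (b), and $\Omega$ is an open disc bounded by $O$.

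*Proof.* No spine edge is crossed, because its weight exceeds $\sigma$. The spines and $\gamma$ therefore form a plane subdivision of the triangle $smt$ with the sides $sm$ and $mt$ doubled. This plane graph has two digonal faces and two triangular faces.

The inner vertices of $U$ induce a connected graph, which is attached to both $u_1$ and $u_1'$. So $U$ lies in a triangular face, and this face is bounded by $\gamma$ and the spine of $U$. Likewise, $\bar U$ lies in the other triangular face. Lemma 4 applies to both, with equality.

Every inner vertex of $U$ other than $z,z'$ is joined to the spine by a path avoiding the roof. As the roof is uncrossed, nothing is drawn between it and $\gamma$. The same holds for $\bar U$, so $\Omega$ is bounded by $O$. ∎

## 4. The ring

Put
$$N=130000,\qquad W=Nw,\qquad \kappa=N^2\sigma+2W.$$
Construct a *tile* $T$ from $H$ as follows.

1. Multiply all weights by $N$.
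2. Replace $f$ by a path $z'\to a\to d\to z$ with weights $N,\ N-1,\ N$.
3. Replace $\bar f$ by a path $\bar z'\to b\to\bar z$ with weights $N,\ N$.
4. Add two *links* $a\to b$ and $b\to d$, each of weight 1.

Flow is conserved. The tile is acyclic: order the inner vertices by listing the first halves of (1) in both copies, then $a,b,d$, then the second halves. So $T$ is a network of value $W$.

The *body* of $T$ is $T$ without its links. As an unweighted graph, it is a subdivision of $H$.

For $n\ge3$, let $G_n$ be the multigraph obtained from $n$ copies of $T$ by identifying the sink of each with the source of the next, cyclically. The identified vertices are the *junctions*.

**Proposition 6.** There is a constant $C_0$ such that, for every $n\ge3$ and every single edge $e$ of the multigraph $G_n$,
$$\operatorname{cr}(G_n-e)\le n(\kappa-2)+C_0 .$$

*Proof.* We may assume that $e$ lies in tile 1. Divide an annulus into $n$ sectors, numbered clockwise. In sectors $2,\dots,n$, draw the corresponding bodies in the standard way, with $f$ facing the outside of the annulus and $\bar f$ facing the inside. Each body costs $N^2\sigma$.

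In sector 1, draw all of tile 1 with its vertices in topological order and all edges running monotonically clockwise. This takes at most a constant number $C_0$ of crossings. A generic radial segment in this sector meets each strand of the tile exactly once. So some radial segment $\rho$ across the annulus meets $e$ and exactly $W-1$ other edges. Delete $e$.

It remains to draw the $2(n-1)$ links of the other tiles. Start each at its end on $f$, go clockwise outside the annulus to $\rho$, cross the annulus beside $\rho$, and return anticlockwise inside the annulus to its end on $\bar f$. These routes can be nested, so that no two cross. Each has $W-1$ crossings. The total is at most $C_0+(n-1)(N^2\sigma+2W-2)$. ∎

**Proposition 7.** $\operatorname{cr}(G_n)\ge n\kappa$.

*Proof.* Fix a drawing of $G_n$ as a weighted graph. We assign cost at least $\kappa$ to every tile, without assigning any cost twice.

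First ignore the links, and regard each body as a copy of $H$ with the original weights of $H$. In these weights, define the *score* of a tile to be the cost of the crossings within its body, plus half the cost of the crossings between its body and other bodies. A tile is *good* if its score is at most $\sigma$, and *bad* otherwise. Assign the actual cost of crossings between body edges to the tiles in the same proportions.

*Bad tiles.* A bad tile has score at least $\sigma+\frac12$. Every actual weight in a body is at least $N-1$ times its weight in $H$. So a bad tile receives at least
$$(N-1)^2\left(\sigma+\tfrac12\right)\ge N^2\sigma+N\left(\tfrac N2-2\sigma-1\right)=N^2\sigma+44003N>\kappa .$$

*Bodies of good tiles.* Consider a good tile with source $s$ and sink $t$. Concatenating strands of $H$ in the other bodies gives $w$ paths from $t$ to $s$. If all of them crossed the body of our tile, its score would be at least $w/2>\sigma$. So one of them does not, and Lemma 5 applies to this body.

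The crossings within the body thus use up the entire score $\sigma$. Hence no other body crosses it, and all junctions other than $s,t$ lie in its face $\Omega$. By (a), the tile has received exactly $N^2\sigma$. We must find a further $2W$ among the crossings that involve links.

*Closed curves around the ring.* In each tile we choose $W$ curves from source to sink, contained in the drawing. In a bad tile, take the $W$ strands of $T$.

In a good tile, decompose $H$ into $w$ strands so that the strand through $f$ enters $z'$ and leaves $z$ along the two crossing arcs given by (b). Shortcut this strand at their crossing, so that it no longer uses $f$. Do the same for $\bar f$, and take $N$ copies of each of the $w$ resulting curves. These curves use no links and avoid $a,b,d$.

Concatenating gives $W$ closed curves around the ring. The number of these curves that use an edge is at most its weight, and none uses a link of a good tile.

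*Each curve contributes 2 to each good tile.* Fix a good tile and one of the closed curves $C$. Let $C^*$ be the part of $C$ that runs through the other tiles.

Suppose first that $C^*$ crosses the body of our tile. It must do so along a link of a bad tile. This crossing costs at least $N-1\ge2$, and no other curve uses that link. Assign 2 to our tile.

Otherwise the interior of $C^*$ lies in $\Omega$, since it passes through a junction other than $s,t$. Take either link of our tile, and join its ends by a curve $\beta$ through $\Omega$ in general position. On the boundary $O$ of $\Omega$, the ends of $\beta$ separate $s$ from $t$. So $C^*$ crosses $\beta$ an odd number of times, while the rest of $C$ is disjoint from $\beta$. The link and $\beta$ form a closed curve, and two closed curves on the sphere cross an even number of times. Thus $C$ crosses the link. Assign 1 to our tile for each of its two links. A crossing between a link and an edge of weight $j$ costs $j$ and is used in this way by at most $j$ curves.

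Each good tile has now received a further $2W$. The crossings used for it are of two kinds: its body with a link of a bad tile, or one of its links with an edge that is not a link of a good tile. So no such crossing is used for two tiles, and none was assigned earlier. ∎

Propositions 6 and 7 already disprove the conjecture. We next obtain the additional properties stated in Theorem 1.

## 5. Simple 4-regular 4-connected examples

Consider the drawing of tiles $2,\dots,n$ in Proposition 6. At every vertex, the incoming edges are consecutive in the rotation. This is automatic at vertices with three neighbours. It is clear at the junctions and at $m$, and it follows from the coordinates at $p,q,c,z$ and their mirror images. At $b$, the nesting of the links puts $a\to b$ next to $\bar z'\to b$.

Use these rotations in every tile. At a vertex $v$ of the multigraph $G_n$, number the incoming edges $1,\dots,D$ from left to right, facing along the flow. Number the outgoing edges in the same way. Here $D=D(v)\ge N$.

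Replace $v$ by a planar *block*, as follows. Take $D$ parallel directed wires, where wire $i$ continues incoming edge $i$ into outgoing edge $i$. Perform $L$ successive *sweeps*. A sweep pinches wires $1,2$ together at a new vertex, then wires $2,3$, and so on up to wires $D-1,D$. We identify the sweep with the directed path formed by its $D-1$ vertices.

Call the resulting graph $G_{n,L}$. Every vertex has two incoming and two outgoing edges. A directed path through a block meets all its sweeps. Every directed cycle passes through all $n$ junction blocks.

**Proposition 8.** If $L>2n\kappa$, then $G_{n,L}$ is simple and 4-connected, $\operatorname{cr}(G_{n,L})\ge n\kappa$, and $\operatorname{cr}(G_{n,L}-e)\le n(\kappa-2)+C_0$ for every edge $e$. Here $C_0$ is an absolute constant.

*Proof.* *Upper bound.* We may assume that $e$ lies in tile 1, including its two junction blocks. In the proof of Proposition 6, choose the monotone drawing of tile 1 to respect the numbering at every vertex. It still has a bounded number of crossings. All blocks can now be inserted without new crossings, and those of tile 1 can be drawn monotonically. Choose $\rho$ through $e$ and route the links as before.

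*Lower bound.* Suppose $G_{n,L}$ has a drawing with fewer than $n\kappa$ crossings. Each block has a sweep with no crossed edge. Contract one such sweep in each block to a point.

Every other vertex has two incoming and two outgoing edges. Whatever their rotation, the vertex can be split without a new crossing into two vertices, each with one incoming and one outgoing edge. Do this at all such vertices. Each edge $x\to y$ of $G_n$ then extends to a directed path from the contracted sweep of $x$ to that of $y$. We have drawn a subdivision of $G_n$ with fewer than $n\kappa$ crossings, contrary to Proposition 7.

*Simplicity.* There are no parallel edges inside a block, since $D\ge3$. Parallel edges between blocks would be the last two outgoing edges of one block and the first two incoming edges of another. They would come from a parallel class of size exactly two in $G_n$, and there is no such class.

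*Connectivity.* Let $Z$ be a set of at most three vertices, and let $Y$ be the union of the sweeps that avoid $Z$. Wires $1,3,5,7$ of a block are disjoint and meet all its sweeps. Similarly, a parallel class of at least seven edges of $G_n$ gives four disjoint wires through both of its blocks. The bodies form a connected spanning subgraph of $G_n$, so $Y$ lies in one component of $G_{n,L}-Z$.

Let $v\notin Y\cup Z$. We claim that there are two directed paths from $v$ to $Y$ that share only $v$. Otherwise, by Menger's theorem, some vertex $x\ne v$ meets all directed paths from $v$ to $Y$. Let $R$ be the set of vertices reachable from $v$ by directed paths avoiding $x$. It misses $Y$, so it induces an acyclic digraph.

At most two edges leave $R$, since they all end at $x$. So at most two edges enter $R$, and these must be the two edges entering $v$. If $R=\{v\}$, then $v$ sends two edges to $x$. Otherwise $v$ sends two edges to the second vertex in a topological order of $R$. Both cases contradict simplicity, which proves the claim.

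Symmetrically, there are two directed paths from $Y$ to $v$ that share only $v$. Choose all four paths to meet $Y$ only at an end. They are disjoint except at $v$, because every directed cycle has at least three vertices in $Y$. One of them avoids $Z$. Hence $G_{n,L}-Z$ is connected. ∎

*Proof of Theorem 1.* Given a large $k$, let $n$ be the largest integer with $n(\kappa-2)+C_0<k$. Then
$$n\kappa\ge\frac{\kappa}{\kappa-2}\,k-O(1).$$
Since $\kappa<1.8\cdot10^{14}$, this is at least $(1+10^{-14})k$ for large $k$. By Proposition 8, all the graphs $G_{n,L}$ with $L>2n\kappa$ have the required properties. The upper bound $M(k)=O(k)$ is in [11]. ∎

## 6. Graphs with many vertices of odd degree

We use two known facts.

- For every edge $e$, we have $\operatorname{cr}(G)\le\operatorname{cr}(G-e)+|E(G)|$. This is due to Pach and Tóth; see [6, Lemma 2].
- For every $\delta>0$ there is $R$ such that every planar graph on $n$ vertices has a set of at most $\delta n$ vertices whose removal leaves components of order at most $R$. This is due to Lipton and Tarjan [9].

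These facts are also the starting point of [6], and rerouting along short paths is used in [1, 6, 11]. Here we redraw a whole finite region, chosen in a local limit.

*Proof of Theorem 2.* Suppose $J_1,J_2,\dots$ are counterexamples with $K_i=\operatorname{cr}(J_i)\to\infty$, and put $n_i=|V(J_i)|$. Deleting any edge of $J_i$ lowers its crossing number by more than $\eta K_i$. So $J_i$ has no bridge, the orders of its nontrivial components tend to infinity, and the first fact gives $K_i=O(n_i)$.

**Step 1: a limit with at most two ends.** Apply the second fact to an optimal drawing of $J_i$ with its crossings turned into vertices. Since degrees are bounded, for every $\delta>0$ we can delete at most $\delta n_i$ edges of $J_i$ to leave components of order at most $R(\delta)$. Call these components *pieces*, and call the endpoints of deleted edges *terminals*. Fix such a deletion for each $r\ge1$, with $\delta=\delta_r$ chosen below.

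Let $B(v,r)$ be the ball of radius $r$ about $v$. Call $v$ *$r$-bad* if $B(v,r)$ contains a terminal, or if removing $B(v,r)$ from the piece of $v$ leaves at least three components containing terminals. Let $b_r$ bound the order of a ball of radius $2r$. At most $2b_r\delta_rn_i$ vertices are $r$-bad for the first reason.

We count the others by the argument of Burton and Keane [4]. In each piece, choose at least a $1/b_r$ fraction of them with pairwise disjoint balls. Contract these balls, and take a minimal tree in the contracted piece containing all its terminals. Each contracted ball has degree at least three in this tree, and every leaf is a terminal. So there are no more chosen balls than terminals.

In total, at most $4b_r\delta_rn_i$ vertices are $r$-bad. Choose $\delta_r$ with $4b_r\delta_r<2^{-r}\eta$. Then some vertex $o_i$ of odd degree is not $r$-bad for any $r$.

After passing to a subsequence, the rooted graphs $(J_i,o_i)$ converge locally to an infinite connected rooted graph $(\Gamma,o)$. This means that we can identify $B(o_i,r_i)$ with $B(o,r_i)$ for some $r_i\to\infty$.

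Suppose $\Gamma-B(o,r)$ had three infinite components. For large $i$, the piece of $o_i$ lies in the identified ball, and $B(o_i,r)$ contains no terminal. Each of the three components would then contain a terminal of that piece, making $o_i$ $r$-bad. Therefore $\Gamma$ has one or two ends.

**Step 2: choosing the edge.** If $\Gamma$ has one end $\omega_1$, put $\omega_2=\omega_1$, $V_1=V(\Gamma)$, $V_2=\varnothing$ and $\lambda=0$. Let $e$ be any edge at $o$.

If $\Gamma$ has two ends $\omega_1,\omega_2$, let $(V_1,V_2)$ be a minimum edge cut separating them, with $\omega_j$ on the side $V_j$. Let $\lambda$ be its size. For each large $r$, Menger's theorem gives $\lambda$ edge-disjoint paths between the two infinite components of $\Gamma-B(o,r)$. Since $o$ has odd degree, these paths miss an edge at $o$. Choose an edge $e$ that is missed for infinitely many $r$.

In both cases $\Gamma-e$ is connected. Indeed, $e$ does not separate two ends, and a bridge with a finite side would be a bridge of $J_i$ for large $i$.

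**Step 3: edge lengths.** Take an optimal drawing $\mathcal D_i$ of $J_i-e$. In it, no edge crosses itself and any two edges cross at most once. After passing to a further subsequence, the limit
$$\ell(xy)=\lim_{i\to\infty}\frac{\text{number of crossings on }xy\text{ in }\mathcal D_i}{K_i}$$
exists for every edge $xy$ of $\Gamma-e$. The total length $\Lambda=\sum\ell(xy)$ is at most 2.

Let $\operatorname{dist}$ be the path pseudometric on $\Gamma-e$ defined by $\ell$. Since $\ell$ is summable, the diameters of the infinite components of $\Gamma-B(o,r)$ tend to zero. So $\operatorname{dist}$ extends to the ends, and the paths of Step 2 give
$$\lambda\operatorname{dist}(\omega_1,\omega_2)\le\Lambda.\tag{2}$$
For $v\in V_j$, put $\varphi(v)=\operatorname{dist}(v,\omega_j)$. For each $\theta>0$, the set $\{\varphi>\theta\}$ is finite.

Fix $0<\alpha<\eta/(3\lambda+4)$. Choose a finite vertex set $S_0$ that contains the endpoints of $e$ and of all cut edges, and whose incident edges have total length at least $\Lambda-\alpha$. Let $\nu(\theta)$ be the number of edges leaving $S_0\cup\{\varphi>\theta\}$.

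An edge $xy$ not incident with $S_0$ contributes to $\nu(\theta)$ only for $\theta$ in an interval of length $|\varphi(x)-\varphi(y)|\le\ell(xy)$. Thus $\int_0^\alpha\nu(\theta)\,d\theta<\infty$. Hence some $\theta\in(0,\alpha)$ satisfies $\theta\nu(\theta)<\alpha$. Fix it, and put $S=S_0\cup\{\varphi>\theta\}$.

**Step 4: redrawing.** For each end, choose a vertex $x_j\notin S$ with $\operatorname{dist}(x_j,\omega_j)\le\theta$. In $\mathcal D_i$, erase all edges incident with $S$. Only $O(1)$ crossings involve two erased edges, so this removes at least $(\Lambda-\alpha-o(1))K_i$ crossings.

Move the vertices of $S\cap V_j$ next to $x_j$. Draw the erased edges, and $e$, as follows.

- Edges inside $S\cap V_j$ are drawn near $x_j$.
- An edge from $S\cap V_j$ to a vertex $v\notin S$ has $v\in V_j$ and $\varphi(v)\le\theta$. Draw it along an $x_j$–$v$ path of length at most $3\theta$.
- Draw the $\lambda$ cut edges along an $x_1$–$x_2$ path of length at most $\operatorname{dist}(\omega_1,\omega_2)+3\theta$.

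Here we follow the curves that represented these paths in $\mathcal D_i$. The paths are fixed and finite, and degrees are bounded. So the crossings near vertices and between new edges number $O(1)$ as $i\to\infty$. We obtain a drawing of $J_i$, and by (2),
$$\frac{K_i-\operatorname{cr}(J_i-e)}{K_i}\le-(\Lambda-\alpha)+3\theta\nu(\theta)+\lambda\bigl(\operatorname{dist}(\omega_1,\omega_2)+3\theta\bigr)+o(1)\le(3\lambda+4)\alpha+o(1).$$
For large $i$ this is less than $\eta$, a contradiction. ∎

Two questions remain open: the value of $\limsup M(k)/k$, which lies in $(1,\frac32]$, and whether the bound $k+O(\sqrt k)$ holds for cubic graphs.
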